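# On the reduction of Broué's Conjecture to the quasi-simple groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** Broué's Conjecture [1] asserts that a block with abelian defect groups is derived equivalent to its Brauer correspondent. For principal blocks, Marcus [10] reduced it to a statement on simple groups and their $p'$-automorphisms (see also [2]). Like the reduction of Fong and Harris for isotypies [5], his argument rests on the structure of the groups with abelian Sylow $p$-subgroups. An arbitrary block puts no such restriction on the group, and to our knowledge no reduction has been published in that generality. The nearest results are the $p$-solvable case [6], the treatment of wreath products in [13], the case of a cyclic or Klein four hyperfocal subgroup [7], and the reduction of Donovan's Conjecture for abelian defect groups [4].

Here we obtain the reduction for all blocks and all primes, over a discrete valuation ring as well as over a field. The conjecture itself is proved only in the case of Corollary 1.7, and we make no claim about its splendid refinement.

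**1.2.** We adapt the method by which Puig [18] reduced his refinement of Alperin's Conjecture. He chooses an equivariant statement which reproduces itself along normal subgroups. He describes the source algebra of a $p'$-extension by splitting a group of units normalizing the defect group, and he handles the components by tensor induction.

The new difficulty is that an abstract derived equivalence has no evident reason to pass through a central $p$-extension or a normal subgroup of $p$-power index. We apply Puig's splitting to the normalizer of a hyperfocal subalgebra. This isolates a tensor factor which carries all such $p$-sections (Theorem 3.6), and any equivalence can be corrected so as to respect that factor (Proposition 3.9).

**1.3.** Fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. Let $\mathcal O$ be either $k$ or a complete discrete valuation ring of characteristic zero with residue field $k$. In the second case, $\mathcal O$ is assumed to contain the $|G|$-th roots of unity for the groups $G$ under discussion.

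A *triple* $(G,N,c)$ consists of a finite group $G$, a normal subgroup $N$ of index prime to $p$, and a $G$-stable block $c$ of $N$ with an abelian defect group $D$. We set
$$X=G/N,\qquad G'=N_G(D),\qquad N'=N_N(D) \tag{1.3.1}$$
and denote by $c'$ the Brauer correspondent of $c$ in $N'$. Since $G'/N'\cong X$, both $\mathcal OGc$ and $\mathcal OG'c'$ are $X$-graded.

**1.4.** We consider the following statement about a triple; graded equivalences are defined in 2.6.

**(B)** *There is an $X$-graded derived equivalence between $\mathcal OGc$ and $\mathcal OG'c'$ which, for every group $Y$ between $N$ and $G$, matches each block of $Y$ covering $c$ with its Brauer correspondent.*

For $G=N$ this is Broué's Conjecture. Equivariance under $p'$-extensions is already required for principal blocks in [10] and [23]. The condition on Brauer correspondents can always be arranged when $X$ is abelian (4.9).

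**Theorem 1.5.** *Let $(G,N,c)$ be a triple with defect group $D$. Assume that* (B) *holds for every triple $(H,L,d)$ satisfying the two conditions below.*

1.5.1. *$L$ is quasi-simple, $Z(L)$ is a $p'$-group and $L/Z(L)$ is involved in $N$.*

1.5.2. *The defect groups of $d$ are nontrivial and isomorphic to subgroups of $D$.*

*Then* (B) *holds for $(G,N,c)$. In particular, $\mathcal ONc$ and $\mathcal ON'c'$ are derived equivalent.*

**1.6.** Thus (B) holds for all triples if and only if it holds for the quasi-simple groups with $p'$-centre. For such a group $L$, it depends only on $d$ and on the image of $H$ in $\mathrm{Out}(L)$, which is a $p'$-group (4.9). Neither outer automorphisms of order $p$ nor the $p$-part of the Schur multiplier need be examined. The classification of the finite simple groups is used only through the solvability of their outer automorphism groups. The following unconditional consequence contains the $p$-solvable case of the conjecture.

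**Corollary 1.7.** *If all the composition factors of $N$ have cyclic Sylow $p$-subgroups, then* (B) *holds for every triple $(G,N,c)$. In particular, Broué's Conjecture holds for all the blocks of $N$ with abelian defect groups.*

## 2. Notation and known results

**2.1.** Algebras are free of finite rank over their base ring; $A^*$ is the group of units of $A$ and $J(A)$ its radical. The ring $W$ of Witt vectors of $k$ maps to $\mathcal O$. Blocks are idempotents, denoted by the same letter over $W$, $\mathcal O$ and $k$. Our general reference is [9].

Given a triple, we fix a maximal Brauer pair $(D,e)$ of $c$. For $P\le D$, let $e_P$ be the block of $C_N(P)$ with $(P,e_P)\le(D,e)$. We write $\mathrm{Br}_v$ and $e_v$ when $P=\langle v\rangle$. The inertial quotient $E=N_N(D,e)/C_N(D)$ is a $p'$-group, and
$$D=Q\times R,\qquad\text{where } Q=[D,E]\text{ and } R=C_D(E). \tag{2.1.1}$$
As $G=N\cdot N_G(D,e)$, the group $X$ acts on $R$. The pair $(D,e)$ is also maximal for $e_P$, with inertial quotient $C_E(P)$. The triple $(G',N',c')$ has the same $D$, $e$, $E$ and $R$.

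**2.2.** Let $N\le Y\le G$ and $Y'=N_Y(D)$. The blocks $f$ of $Y$ covering $c$ have defect group $D$. They correspond bijectively to the blocks $f'$ of $Y'$ covering $c'$ by the rule $\mathrm{Br}_D(f)=\mathrm{Br}_D(f')$. Each such $f$ is supported on the $p'$-elements of $N\cdot C_Y(D)$, by Osima's theorem and [18, Proposition 3.8] (see also [3]).

**2.3.** A theorem of Watanabe [24], used in this form in [8], says that $a\mapsto\mathrm{Br}_R(a)e_R$ is an algebra isomorphism $Z(kNc)\cong Z(kC_N(R)e_R)$. Applying it to $c$ and to $e_r$, we obtain for each $r\in R$ an isomorphism
$$Z(kNc)\cong Z(kC_N(r)e_r),\qquad a\mapsto \mathrm{Br}_r(a)e_r. \tag{2.3.1}$$
Let $\zeta_r$ be the preimage of $re_r$. Then $r\mapsto\zeta_r$ is an injective $X$-equivariant group homomorphism, and
$$\mathrm{Br}_P(\zeta_r)e_P=re_P\qquad\text{whenever } r\in P\le D. \tag{2.3.2}$$
Taking $P=\langle v,r\rangle$ with $v\in D$, we see that $\mathrm{Br}_v(\zeta_r)e_v$ is the element $\zeta_r$ of the block $e_v$.

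**2.4.** Let $j$ be a primitive idempotent of $(WNc)^D$ with $\mathrm{Br}_D(j)e\neq0$. It is unique up to conjugation in $(WN)^D$, and it is *full*, meaning that it generates $WNc$ as an ideal. The source algebra $A=j\mathcal ONj$ is free of rank prime to $p$ over $\mathcal OD$, and $A(D)\cong kD$. A unit of $A$ normalizing $Dj$ acts on $D$ as an element of $E$ [15, Theorem 3.1].

In characteristic zero, by [17, Theorem 1.8], $A$ has a *hyperfocal subalgebra*. This is a $D$-stable unitary subalgebra $\tilde A$ containing $Qj$ such that
$$A=\bigoplus_{r\in R}\tilde A\,r, \tag{2.4.1}$$
and it is unique up to conjugation by $(A^D)^*$.

**2.5.** Let $m$ be a $G$-stable block of defect zero of a normal subgroup $M$, and set $S=kMm$. The products $s^{-1}g$, where $g\in G$ and $s\in S^*$ act alike on $S$, form a central extension $\hat G$ of $G/M$ by $k^*$. The evident decomposition over $k$ lifts to a $G/M$-graded isomorphism [9, §6.8]
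$$\mathcal OGm\cong\mathcal OMm\otimes\mathcal O_*\hat G, \tag{2.5.1}$$
the last factor being the twisted group algebra.

Let $P$ be a $p$-subgroup of $G$ with $S(P)\ne0$. Then $S(P)$ is a matrix algebra, and the action of $P$ lifts uniquely to a homomorphism $P\to S^*$. By a theorem of Dade, proved in [16], the map $\mathrm{Br}_P\colon(S^P)^*\to S(P)^*$ extends to a homomorphism $\varphi$ on the normalizer in $S^*$ of the image of $P$, such that $s$ and $\varphi(s)$ act alike on $S(P)$.

**2.6.** A *crossed product* is an $X$-graded algebra $\mathcal B$ with a unit in each degree; $X$ then acts on $Z(\mathcal B_1)$. For a bounded complex $T$ of finitely generated projective right $\mathcal B_1$-modules, set $\mathcal T=T\otimes_{\mathcal B_1}\mathcal B$. Its endomorphism algebra in the homotopy category is graded, with $\mathrm{Hom}(T,T\otimes\mathcal B_x)$ in degree $x$.

A *graded equivalence* between crossed products $\mathcal A$ and $\mathcal B$ is a tilting complex $T$ together with a graded isomorphism $\theta\colon\mathcal A\cong\mathrm{End}(\mathcal T)$. In that case $T\otimes\mathcal B_x\cong T$ for all $x$. Hence, for each subgroup $U$ of $X$, the complex $T\otimes\mathcal B_U$ is tilting, and $\mathcal A_U$ and $\mathcal B_U$ are derived equivalent [19].

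An element $b$ centralizing $\mathcal B_1$ defines the endomorphism $t\otimes y\mapsto t\otimes by$ of $\mathcal T$. This gives a graded algebra homomorphism
$$\iota\colon C_{\mathcal B}(\mathcal B_1)\longrightarrow C_{\mathcal A}(\mathcal A_1). \tag{2.6.1}$$
It restricts to the usual isomorphisms $Z(\mathcal B_U)\cong Z(\mathcal A_U)$, and it is $X$-equivariant on $Z(\mathcal B_1)$.

By [11, Theorem 2.4], graded equivalences come from two-sided tilting complexes of graded bimodules. They can therefore be composed and inverted, along with the isomorphisms of centres. If $i$ is a full idempotent of $\mathcal A_1$, then $\mathcal A$ and $i\mathcal Ai$ are graded equivalent, the centres being related by multiplication by $i$.

We call a graded equivalence between $\mathcal OGc$ and $\mathcal OG'c'$ *compatible* if $\mathrm{Br}_D(\iota(f'))=\mathrm{Br}_D(f')$ for all $Y$ and $f'$ as in 2.2. Statement (B) says that a compatible one exists.

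**2.7.** Let $\Lambda$ be a commutative algebra with an action of $X$. A crossed product *over* $\Lambda$ is a crossed product $\mathcal B$ with an equivariant homomorphism $\Lambda\to Z(\mathcal B_1)$ making $\mathcal B_1$ free over $\Lambda$. For an equivariant homomorphism $\Lambda\to\Lambda'$ of commutative algebras, $\Lambda'\otimes_\Lambda\mathcal B$ is a crossed product over $\Lambda'$, with
$$(\lambda\otimes a)(\mu\otimes b)=\lambda\,{}^x\mu\otimes ab\qquad(a\in\mathcal B_x). \tag{2.7.1}$$
A graded equivalence between crossed products over $\Lambda$ is *$\Lambda$-linear* if $\iota$ is. The next lemma is a graded form of [20, Theorem 2.1].

**Lemma 2.8.** *A $\Lambda$-linear graded equivalence between $\mathcal A$ and $\mathcal B$ induces a graded equivalence between $\Lambda'\otimes_\Lambda\mathcal A$ and $\Lambda'\otimes_\Lambda\mathcal B$, whose homomorphism 2.6.1 sends $1\otimes b$ to $1\otimes\iota(b)$.*

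**Proof.** The endomorphism complex of $\mathcal T$ is a bounded complex of projective left $\Lambda$-modules. Its cohomology is the free module $\mathcal A$ in degree zero, so it splits. Its tensor product with $\Lambda'$ is the endomorphism complex of $\Lambda'\otimes_\Lambda\mathcal T$, with multiplication 2.7.1. The cohomology of the latter is thus $\Lambda'\otimes_\Lambda\mathcal A$ in degree zero. Finally, $\Lambda'\otimes_\Lambda T$ generates the perfect complexes because $T$ does. ∎

## 3. Source algebras of $p'$-extensions

**3.1.** Fix a triple $(G,N,c)$. Koshitani and Külshammer [8] use the units $\zeta_r$ to split blocks over $k$; the corresponding problem in characteristic zero is discussed in [25]. We need lifts of the $\zeta_r$ of finite order. A related central unit of the principal block occurs in [21]. Our construction uses logarithms, and the next lemma is an orbit count of the kind underlying the group logarithm of Oliver and Taylor [14]. Let $\kappa(a)$ denote the coefficient of $1$ in an element $a$ of a group algebra.

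**Lemma 3.2.** *Let $t\in N$ have $p$-part $v$. Let $x\in WN$ commute with $t$ and be nilpotent modulo $p$, and let $x_0$ be the part of $x$ supported on $C_N(v)$. For every $w\in Z(WN)$,*
$$\kappa\big(\log(1+x)\,tw\big)\equiv\kappa\big(\log(1+x_0)\,tw\big)\pmod{pW}. \tag{3.2.1}$$

**Proof.** The reduction of $x_0$ is $\mathrm{Br}_v(x)$, which is nilpotent, so both series converge. Write $x=\sum x_gg$. Then $\kappa(x^ntw)-\kappa(x_0^ntw)$ is the sum of the terms
$$x_{g_1}\cdots x_{g_n}\,\kappa(g_1\cdots g_ntw)$$
over the $n$-tuples not centralized by $v$. The permutation
$$\tau(g_1,\dots,g_n)=(g_2,\dots,g_n,tg_1t^{-1})$$
preserves this set of tuples and the value of each term, and $\tau^n$ is conjugation by $t$.

If a $\tau$-orbit has length $o$, then $o/\gcd(o,n)$ is the length of a $\langle t\rangle$-orbit on which $v$ acts nontrivially. It is divisible by $p$, so $o\in pnW$. Dividing by $n$ and summing over $n$ with alternating signs gives 3.2.1. ∎

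**Proposition 3.3.** *Let $r\in R$, and let $z\in Z=Z(WNc)$ lift $\zeta_r$. Then $\log z\in pZ$.*

**Proof.** We use induction on $|N|$. Set $\ell=\log z$, computed with identity element $c$, and suppose that $\ell\notin pZ$. Then $y=p^a\ell$ lies in $Z\setminus pZ$ for some $a\ge0$.

Let $t\in N$ have a noncentral $p$-part $v$. Take $x=z-c$ in Lemma 3.2, and let $f$ be a block of $C_N(v)$. If $\mathrm{Br}_v(c)f=0$, then $x_0f$ is divisible by $p$, and so is $\log(1+x_0f)$. Otherwise we may assume, after conjugation, that $v\in D$ and $f=e_v$. By 2.3, $f+x_0f$ then lifts the element $\zeta_r$ of $e_v$, so $\log(1+x_0f)$ is divisible by $p$ by induction. Summing over $f$ and using 3.2.1 with $w=1$, we get $\kappa(\ell t)\in pW$.

Hence, modulo $p$, the element $y$ is supported on elements whose $p$-part lies in $Z(N)$. Multiplication by a block preserves the span of the $p$-regular class sums. So the same support condition holds for
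$$\eta=\mathrm{Br}_r(y)e_r .$$

Now let $\bar\imath$ be an idempotent of $kC_N(r)e_r$, and lift it through $\mathrm{Br}_r$ to an idempotent $i$ of $(WNc)^{\langle r\rangle}$. Take $x=(r^{-1}z-1)i$. If $n$ is the order of $r$, then $(1+x)^n=1+(z^n-c)i$. Thus $x$ is nilpotent modulo $p$ and $\log(1+x)=\ell i$. Moreover $\mathrm{Br}_r(x)=0$.

Let $v$ be a $p$-element of $Z(N)$. Lemma 3.2, with $t=r$ and $w=z^{-1}v$, gives
$$\kappa(\ell\, i\,rz^{-1}v)\in pW. \tag{3.3.1}$$
The same holds with $y$ in place of $\ell$. Since $\mathrm{Br}_r(irz^{-1})=\bar\imath$, we obtain $\kappa(\eta\,\bar\imath\,v)=0$.

For a $p'$-element $g$ of $C_N(r)$, the element $ge_r$ is a linear combination of idempotents, so $\kappa(\eta gv)=0$. Together with the support condition, this gives $\eta=0$. By 2.3.1 we get $y\in pZ$, a contradiction. ∎

**Corollary 3.4.** *The homomorphism $r\mapsto\zeta_r$ lifts to an $X$-equivariant homomorphism $r\mapsto z_r$ from $R$ to $Z(WNc)^*$ with the following properties.*

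3.4.1. *$z_v=vc$ for every $p$-element $v$ of $Z(N)$.*

3.4.2. *$z_r\in WM\cdot r$ whenever $M\trianglelefteq N$ and $N=MD$.*

**Proof.** For any commutative local $W$-algebra $Z$, the logarithm maps $1+pZ$ onto $pZ$. Its kernel is trivial for odd $p$, and is $\{\pm1\}$ for $p=2$. Indeed, for odd $p$ the exponential is its inverse. For $p=2$, it maps $1+4Z$ isomorphically onto $4Z$; moreover $(1+2x)^2=1+4(x+x^2)$, and $x\mapsto x+x^2$ is a two-to-one surjection of $Z$ by Hensel's Lemma.

By Proposition 3.3, the lifts of the $\zeta_r$ with logarithm zero therefore form an $X$-stable group $\hat R$ mapping onto $R$, with the kernel just described. It contains the elements $vc$ of 3.4.1. For odd $p$ this defines $z_r$.

For $p=2$, consider the determinant of $\hat R$ acting on $jWNj\otimes_{WD}W$. Its values are roots of unity of $2$-power order in $W$, hence $\pm1$. It is $X$-invariant by the uniqueness of $j$. It is $1$ on each $vc$, and it is $-1$ on $-c$ because the rank is odd. We take $z_r$ in its kernel.

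In 3.4.2, the abelian $p$-group $N/M$ grades both sides of 2.3.1, since blocks are supported on $p'$-elements. So $\zeta_r$ has degree $rM$, and it has a lift $z$ of that degree. With $n$ the order of $r$, the element $\log z=n^{-1}\log z^n$ lies in $pZ_1$, where $Z_1$ is the identity component of $Z(WNc)$. Hence $\log z=\log w$ for some $w\in c+pZ_1$, and $z_r=\pm zw^{-1}$. ∎

**3.5.** Call a homomorphism $h\colon R\to Z(\mathcal ONc)^*$ *admissible* if it is $X$-equivariant and $\mathrm{Br}_D(h(r))e=re$ for all $r\in R$. Corollary 3.4 provides one. Set $\mathcal A=j\mathcal OGj$, so that $\mathcal A_1=A$. The second half of the next proof follows Puig's argument in [18, 3.3 and Theorem 3.10].

**Theorem 3.6.** *There is a graded unitary subalgebra $\tilde{\mathcal A}$ of $\mathcal A$, itself a crossed product, such that for every admissible $h$ the map*
$$\mu_h\colon\mathcal OR\otimes\tilde{\mathcal A}\longrightarrow\mathcal A,\qquad r\otimes a\mapsto h(r)a, \tag{3.6.1}$$
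*is an isomorphism of graded algebras for the multiplication 2.7.1.*

**Proof.** When $\mathcal O=k$, we construct $\tilde A$ and $\tilde{\mathcal A}$ in characteristic zero and reduce them. The next two paragraphs apply in either characteristic.

Decomposition 2.4.1 is a grading by the abelian group $R$ with $D$-stable components. It therefore grades $Z(A)$ and $A(D)=kD$. The identity component $Z_1$ of $Z(A)$ is local.

Let $h$ be admissible, and let $h_r$ be the component of degree $r$ of $h(r)j$. The map $\mathrm{Br}_D$ sends $h_r$ to $r$ and kills the other components. Thus $h_r$ is a unit, and the component of degree $r'\ne r$ lies in $h_{r'}J(Z_1)$. We have $A=\bigoplus h_r\tilde A$, so Nakayama's Lemma and a comparison of ranks give
$$A=\bigoplus_{r\in R}h(r)\tilde A. \tag{3.6.2}$$

Now assume characteristic zero. Let $\mathcal N$ be the group of $X$-homogeneous units of $\mathcal A$ normalizing both $Dj$ and $\tilde A$. For $g\in N_G(D,e)$ there is a unit $w$ of $(\mathcal ON)^D$ such that $w^{-1}g$ commutes with $j$. The unit $w^{-1}gj$ of $\mathcal A$ normalizes $Dj$ and $Qj$, so it conjugates $\tilde A$ to a hyperfocal subalgebra. By the uniqueness in 2.4, $\mathcal N$ meets every degree.

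We claim that $\mathcal N\cap A\subset Z(A)^*\tilde A^*$. An element $a$ of $\mathcal N\cap A$ centralizes $Rj$ by 2.4, so conjugation by $a$ preserves the $R$-grading. Write $a=\sum a_r$ accordingly. Comparing degrees in $ab={}^ab\cdot a$, for homogeneous $b$, gives $a_rb={}^ab\cdot a_r$. The elements $a^{-1}a_r$ are therefore central. Their sum is the identity, so one of them is a unit. For this $r$ we have $a_rh_r^{-1}\in\tilde A^*$, which proves the claim.

Since $Z(A)^*\subset\mathcal N$, we obtain an exact sequence
$$1\to\frac{1+J(Z(A))}{1+J(Z_1)}\to\mathcal N\tilde A^*/\tilde A^*\to X\to1. \tag{3.6.3}$$
Its kernel is abelian and uniquely divisible by $|X|$, so it splits. Choose elements $a_x\in\mathcal N$ representing a complement, with $a_1=j$, and set $\tilde{\mathcal A}=\bigoplus_x\tilde Aa_x$. This is a crossed product. The map $\mu_h$ is multiplicative because $h$ is equivariant, and it is bijective by 3.6.2. ∎

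**3.7.** In particular, an admissible homomorphism makes $\mathcal A$, and hence $\mathcal OGc$, a crossed product over $\mathcal OR$. Moreover, for every block $f$ as in 2.2,
$$fj\in\tilde{\mathcal A}. \tag{3.7.1}$$
Indeed, the image $U$ of $C_Y(D)$ in $X$ acts trivially on $R$. By 2.2, $fj$ is an idempotent of $Z(\mathcal A_U)=\mathcal OR\otimes Z(\tilde{\mathcal A}_U)$. It lies in the second factor because $\mathcal OR$ is local.

We write $j'$, $A'$, $\mathcal A'$ and $\tilde{\mathcal A}'$ for the corresponding objects of the triple $(G',N',c')$.

**Lemma 3.8.** *In characteristic zero, $\mathcal ON'c'$ has at most $|R|$ central units of $p$-power order, up to scalars.*

**Proof.** By Külshammer's structure theorem [9, §6.14], $\mathcal ON'c'$ is Morita equivalent to a twisted group algebra $\bigoplus_{\sigma\in E}\mathcal OD\,\hat\sigma$ of $D\rtimes E$. Let $z=\sum y_\sigma\hat\sigma$, with $y_\sigma\in\mathcal OD$, be a central unit of $p$-power order there. Then $y_1$ is $E$-invariant. Since $z$ commutes with $D$, each $y_\sigma$ is a multiple of the sum of the elements of $[D,\sigma]$.

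Set $q=p$ for odd $p$, and $q=4$ for $p=2$. For $\sigma\neq1$, the order of $[D,\sigma]$ is divisible by $q$, as $\sigma$ acts nontrivially on this group. On the module induced from a character $\lambda$ of $D$, the matrix of $z$ is therefore the scalar $\lambda(y_1)$ plus $q$ times a matrix with zero diagonal.

The eigenvalues of this matrix are $p$-power roots of unity which are congruent modulo $q$, so they are equal. Having finite order, the matrix is scalar. Thus $z$ and $y_1$ act alike on all these modules, and $z=y_1$.

The coefficient of $d\in D$ in $z$ is $|D|^{-1}\sum_\lambda\lambda(z)\lambda(d)^{-1}$. It lies in a $p$-power cyclotomic field. It is integral away from $p$, and also at the unique prime above $p$. An average of roots of unity which is a nonzero algebraic integer has all its terms equal. So $z$ is a scalar multiple of some $d$, and $d\in R$ by $E$-invariance. ∎

**Proposition 3.9.** *Assume that* (B) *holds for $(G,N,c)$. Let $h$ and $h'$ be admissible for $(G,N,c)$ and $(G',N',c')$ respectively. Then there is a compatible graded equivalence with $\iota\circ h'=h$.*

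**Proof.** Pass to $\mathcal A$ and $\mathcal A'$, and identify $Z=Z(A)$ with $Z(A')$ by a compatible equivalence. Let $\mathcal H$ be the set of equivariant homomorphisms $R\to Z^*$. By formula 3.6.1, each $u\in\mathcal H$ defines graded algebra homomorphisms $\mu_u$ to $\mathcal A$ and $\mu'_u$ to $\mathcal A'$.

It suffices to find $u$ for which both are bijective. Indeed, $\mu_u\mu_h^{-1}$ and $\mu'_u(\mu'_{h'})^{-1}$ are then graded automorphisms sending $h$ and $h'$ to $u$. They fix all the relevant blocks by 3.7.1. Twisting the equivalence by them gives the result.

In characteristic zero, take $u=h$. Each of $h(R)$ and $h'(R)$ consists of $|R|$ linearly independent central units of $p$-power order. By Lemma 3.8 they have the same span. So $\mu'_h$ is surjective, hence bijective.

Now let $\mathcal O=k$. A cyclic decomposition of $R$ identifies $\mathrm{Hom}(R,Z^*)$ with a product of affine subspaces $1+\{y\in Z\mid y^{p^a}=0\}$. Since $|X|$ is prime to $p$, the set $\mathcal H$ is the image of this variety under the morphism $u\mapsto\prod_{x\in X}{}^xu$. It is therefore irreducible. The bijectivity of $\mu_u$ and that of $\mu'_u$ define open subsets containing $h$ and $h'$ respectively, and these subsets must meet. ∎

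## 4. Reduction of the statement (B)

**4.1.** Throughout, $(G,N,c)$ is a triple, $M$ is a normal subgroup of $G$ contained in $N$, and $m$ is a block of $M$ covered by $c$. If $m$ is $G$-stable, then $D\cap M$ is a defect group of $m$. We begin with the two Fong reductions, which have to be carried out on both sides.

**Proposition 4.2.** *Let $G_m$ and $N_m$ be the stabilizers of $m$. Then $(G_m,N_m,cm)$ is a triple sharing a defect group with $c$. If* (B) *holds for it, then* (B) *holds for $(G,N,c)$.*

**Proof.** We have $G=NG_m$, and the first assertion is the Fong–Reynolds theorem. Choose $D$ to be a defect group of $d=cm$. The idempotent $d$ is full in $\mathcal ONc$, and $d\,\mathcal OGd=\mathcal OG_md$.

Let $m'$ be the central idempotent of $\mathcal OC_M(D)$ lifting $\mathrm{Br}_D(m)$. It is orthogonal to its conjugates by $G'\setminus G_m$. Hence $d'=c'm'$ is the Brauer correspondent of $d$, it is full in $\mathcal ON'c'$, and $d'\mathcal OG'd'=\mathcal ON_{G_m}(D)d'$.

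By 2.6 we obtain a graded equivalence between $\mathcal OGc$ and $\mathcal OG'c'$. It is compatible, because $\mathrm{Br}_D(f)=\mathrm{Br}_D(f')$ implies $\mathrm{Br}_D(fd)=\mathrm{Br}_D(f'd')$. ∎

**Proposition 4.3.** *Assume that $m$ is $G$-stable of defect zero. There is a triple $(\check G,\check N,\check c)$, with defect group isomorphic to $D$ and with $\check N$ a central extension of $N/M$ by a $p'$-group, such that* (B) *for this triple implies* (B) *for $(G,N,c)$.*

**Proof.** With the notation of 2.5, choose a finite subgroup $\check G$ of $\hat G$ mapping onto $G/M$, and let $\check N$ be the preimage of $N/M$. Then $\mathcal O_*\hat G$ is a direct factor of $\mathcal O\check G$. By 2.5.1, $c$ corresponds to a block $\check c$ of $\check N$, and $\mathcal OGc$ is a matrix algebra over $\mathcal O\check G\check c$.

Since $D\cap M=1$, the image of $D$ lifts to a unique $p$-subgroup $\check D\cong D$ of $\check G$. Taking Brauer quotients in 2.5.1 shows that $S(D)\ne0$ and $\mathrm{Br}_{\check D}(\check c)\neq0$. The order of a defect group is a Morita invariant, so $\check D$ is a defect group of $\check c$.

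The group $D$ is a defect group of $m$ regarded as a block of $MD$. By the Frattini argument, the normalizer of $DM/M$ in $G/M$ is thus the image of $G'$, which is isomorphic to $G'/C_M(D)$. Its centralizer is the image of $C_G(D)$.

As $S(D)$ is a matrix algebra, $m'=\mathrm{Br}_D(m)$ is a $G'$-stable block of defect zero of $C_M(D)$. Let $\hat G'$ be the extension it defines by 2.5. The rule
$$s^{-1}g\longmapsto\varphi(s)^{-1}g\qquad(g\in G') \tag{4.3.1}$$
is an isomorphism of central extensions from $N_{\hat G}(\check D)$ to $\hat G'$. It is well defined because $\varphi(gm)=gm'$ for $g\in C_M(D)$. For $g\in C_G(D)$ we have $s\in S^D$, and there the rule agrees with $\mathrm{Br}_D$.

Consequently, if blocks $f$ and $\check f$ of intermediate groups correspond by 2.5.1, then 4.3.1 carries $\mathrm{Br}_{\check D}(\check f)$ to $\mathrm{Br}_D(f)$. In particular, $\mathcal OG'c'$ is a matrix algebra over $\mathcal O\check G'\check c'$. The two graded Morita equivalences so obtained respect the Brauer correspondence, and the assertion follows. ∎

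**Proposition 4.4.** *Assume that $m$ is $G$-stable and that $N/M$ is a $p'$-group. If* (B) *holds for $(G,M,m)$, then it holds for $(G,N,c)$.*

**Proof.** Here $D$ is a defect group of $m$. A compatible equivalence $(T,\theta)$ for $(G,M,m)$ satisfies $\iota(c')=c$. Hence $T\otimes_{\mathcal ON_M(D)}\mathcal ON'c'$ and the restriction of $\theta$ to $\mathcal OGc$ form a compatible $X$-graded equivalence. ∎

**Proposition 4.5.** *Let bars denote images modulo $Z=O_p(Z(N))$. If* (B) *holds for $(\bar G,\bar N,\bar c)$, then it holds for $(G,N,c)$.*

**Proof.** Recall that $\bar c$ is a block with defect group $\bar D$, and that $Z\le R$. Counting $D$-orbits in the cosets of $Z$ gives
$$\mathrm{Br}_{\bar D}(\bar a)=\overline{\mathrm{Br}_D(a)}\qquad\text{for } a\in(\mathcal OG)^D. \tag{4.5.1}$$
In particular, the image of $c'$ is the Brauer correspondent of $\bar c$.

Let $C$ be the preimage of $C_{\bar N}(\bar D)$. The quotient $C/C_N(D)$ is a $p$-group, since it acts trivially on $Z$ and on $\bar D$. So the sum $e^*$ of the $C$-conjugates of $\bar e$ is a block, and $(\bar D,e^*)$ is a maximal Brauer pair of $\bar c$. Its normalizer in $\bar N$ is the image of $C\cdot N_N(D,e)$, whose group of fixed points on $\bar D$ is $\bar R$.

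By 4.5.1 we have $\mathrm{Br}_{\bar D}(\bar z_r)\bar e=\bar r\bar e$. Summing over conjugates gives the same equality with $e^*$ in place of $\bar e$. In view of 3.4.1, the homomorphisms of Corollary 3.4 for $N$ and for $N'$ thus induce admissible homomorphisms on $\bar R$.

Proposition 3.9 gives an $\mathcal O\bar R$-linear compatible equivalence for the quotient triple. Cutting by the full idempotents $\bar\jmath$ and $\bar\jmath'$ and using Theorem 3.6, we regard it as an equivalence between
$$\mathcal O\bar R\otimes\tilde{\mathcal A}\qquad\text{and}\qquad\mathcal O\bar R\otimes\tilde{\mathcal A}'.$$
Apply Lemma 2.8 to the homomorphism $\mathcal O\bar R\to\mathcal O\to\mathcal OR$ defined by the augmentation. By Theorem 3.6 again, the result is a graded equivalence between $\mathcal A$ and $\mathcal A'$.

Let $f$ and $f'$ be Brauer correspondents as in 2.2. By 3.7.1, $fj\in\tilde{\mathcal A}$ and $f'j'\in\tilde{\mathcal A}'$. By 4.5.1, the equivalence for the quotient triple matches $1\otimes fj$ with $1\otimes f'j'$. By Lemma 2.8, so does the new one. ∎

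**Proposition 4.6.** *Assume that $m$ is $G$-stable and that $N/M$ is a $p$-group, so that $m=c$ and $N=MD$. Let $H/M$ be a complement of $N/M$ in $G/M$. Set $D_0=D\cap M$, indicate normalizers of $D_0$ by the index $1$, and let $c_1$ be the Brauer correspondent of $c$ in $M_1$. If* (B) *holds for $(H,M,c)$ and for $(G_1,N_1,c_1)$, then it holds for $(G,N,c)$.*

**Proof.** We have $G'\le G_1$, $N_1=M_1D$ and $G_1=N_1H_1$. Thus $(G_1,N_1,c_1)$ is a triple with the same $D$, $e$, $R$, $G'$ and $c'$ as $(G,N,c)$. Since $N/M$ is abelian, $Q\le M$ and $N=MR$. Set $R_0=R\cap M$.

The block $e_0=e_{D_0}$ is the sum of a $D$-orbit of blocks of $C_M(D_0)$. This orbit has one element because $\mathrm{Br}_D(e_0)\ne0$. Hence $(D_0,e_0)$ is a maximal Brauer pair of $c$ in $M$. Moreover,
$$N_M(D_0,e_0)\,D=N_N(D_0,e_0)=C_N(D_0)\,N_N(D,e), \tag{4.6.1}$$
so its inertial quotient has $R_0$ as group of fixed points on $D_0$.

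By 3.4.2 and 2.3.2, the restriction of $r\mapsto z_r$ to $R_0$ is admissible for $(H,M,c)$. The same applies to $(H_1,M_1,c_1)$. Since $z_r\mathcal OHc=r\,\mathcal OHc$, and similarly for $H_1$, multiplication gives isomorphisms
$$\mathcal OGc\cong\mathcal OR\otimes_{\mathcal OR_0}\mathcal OHc,\qquad \mathcal OG_1c_1\cong\mathcal OR\otimes_{\mathcal OR_0}\mathcal OH_1c_1. \tag{4.6.2}$$
Proposition 3.9 provides an $\mathcal OR_0$-linear compatible equivalence between $\mathcal OHc$ and $\mathcal OH_1c_1$. By Lemma 2.8, it extends to a graded equivalence between the two algebras in 4.6.2.

Let $N\le Y\le G$, and let $f_1$ be a block of $Y_1$ covering $c_1$. By 2.2, it is supported on $p'$-elements of $N\cdot C_Y(D)$. Modulo $M$, this group has the central Sylow $p$-subgroup $N/M$, so its $p'$-elements lie in $H$. Hence $f=\iota(f_1)$ can be computed with the equivalence for $H$. This gives $\mathrm{Br}_{D_0}(f)=\mathrm{Br}_{D_0}(f_1)$, and therefore $\mathrm{Br}_D(f)=\mathrm{Br}_D(f_1)$. It remains to compose with a compatible equivalence for $(G_1,N_1,c_1)$. ∎

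**4.7.** For tensor induction we need to express (B) in terms of automorphisms; compare [10] and [13]. Set $B=\mathcal ONc$ and $B'=\mathcal ON'c'$, and let $(T,\theta)$ be a graded equivalence. For $g\in G'$, the map $\theta(gc)$ has the form $t\otimes y\mapsto\rho(g)(t)\otimes gy$. Here $\rho(g)$ is a homotopy class of chain maps of $T$ satisfying $\rho(g)(tb)=\rho(g)(t)\,{}^gb$. For $g,g_1\in G'$, $a\in B$ and $n\in N'$, we have
$$\begin{gathered}\rho(gg_1)=\rho(g)\rho(g_1),\qquad \rho(g)\theta(a)=\theta({}^ga)\rho(g),\\ \rho(n)(t)=\theta(nc)(t)\,n^{-1}.\end{gathered}\tag{4.7.1}$$
Conversely, a tilting complex $T$, an isomorphism $\theta\colon B\cong\mathrm{End}(T)$ and maps $\rho(g)$ satisfying these relations define a graded equivalence by the same formula.

Call $g\in C_G(D)$ *inner* if it acts on $B'$ as conjugation by a unit $u$. Then $t\mapsto\rho(g)(t)u$ is $B'$-linear, so it equals $\theta(a)$ for some $a\in B^*$, and
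$$\iota(u^{-1}g)=a^{-1}g. \tag{4.7.2}$$
Both $a$ and $u$ commute with $D$, and $\mathrm{Br}_D(a)\mathrm{Br}_D(u)^{-1}$ is a unit of the local algebra $Z(kN'c')$. Its residue $\epsilon(g)\in k^*$ does not depend on the choice of $u$.

**Lemma 4.8.** *The equivalence is compatible if and only if $\epsilon(g)=1$ for all inner $g$.*

**Proof.** As in [3], consider the graded algebra $\mathcal C=(\mathcal OG'c')^{N'}$. It maps onto $\bar{\mathcal C}=(kG'c')^{N'}$, and both have local identity components. The homogeneous nonunits of $\bar{\mathcal C}$ span a graded ideal $I$, which is nilpotent because its identity component is. We compare the graded homomorphisms
$$\mathrm{Br}_D\circ\iota,\ \ \mathrm{Br}_D\colon\ \mathcal C\longrightarrow\bar{\mathcal C}/I. \tag{4.8.1}$$

If $\mathcal C_x$ contains no unit, both vanish on it. If it contains a unit $b$, then $\mathcal C_x=Z(B')b$ and $\mathrm{Br}_D(b)\ne0$. Hence $b=u^{-1}g$ for some inner $g$. By 4.7.2, the two maps differ on $\mathcal C_x$ by the factor $\epsilon(g)$. So they coincide if and only if $\epsilon=1$.

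Suppose that they coincide. For $f'$ as in 2.2, the central idempotents $\mathrm{Br}_D(\iota(f'))$ and $\mathrm{Br}_D(f')$ of $kY'$ then have nilpotent difference, so they are equal.

Conversely, suppose that the equivalence is compatible. Let $b\in\mathcal C_x$ be a unit and $n$ the order of $x$. Multiplying $b$ by an $n$-th root of $b^{-n}$ in $Z(B')$, we may assume that $b^n=c'$. If $Y/N=\langle x\rangle$, then $b$ is a linear combination of central idempotents of $\mathcal OY'c'$. The two maps therefore agree on $b$. ∎

**4.9.** This proof shows that $\epsilon$ is a character of a subgroup of $X$. If $X$ is abelian, we can extend it to $X$ and divide $\rho$ by the extension. The resulting equivalence is compatible.

Suppose next that $Z(N)$ is a $p'$-group and that the equivalence is compatible. An element $g$ of $C_G(N)$ has $p'$-order and is inner with $u=c'$. The corresponding $a$ is a central unit of $p'$-order with residue $1$, so $a=c$ and $\rho(g)=1$. Hence $\rho(g)$ depends only on the automorphism of $N$ induced by $g$. By 4.7 and Lemma 4.8, statement (B) then depends only on $N$, $c$ and the image of $G$ in $\mathrm{Out}(N)$.

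**Proposition 4.10.** *Assume that $Z(N)$ is a $p'$-group and that $N$ is the product of $Z(N)$ and of its components $L_i$. Assume also that the block $c_i$ of each $L_i$ covered by $c$ has positive defect. If* (B) *holds for all triples of the form $(H,L_i,c_i)$, then it holds for $(G,N,c)$.*

**Proof.** The group $D$ is the direct product of the defect groups $D_i=D\cap L_i$. The group $N'$ is the product of $Z(N)$ and of the groups $L_i'=N_{L_i}(D_i)$. With $B_i=\mathcal OL_ic_i$ and $B'_i=\mathcal OL'_ic'_i$, multiplication gives isomorphisms
$$B\cong\bigotimes_iB_i,\qquad B'\cong\bigotimes_iB_i'. \tag{4.10.1}$$
The group $G'$ permutes the factors, and $Z(N)$ multiplies $B$ and $B'$ by the same scalars.

Fix an index $i$ in each $G'$-orbit. A Sylow $p$-subgroup of $N/L_i$ is also one of $N_G(L_i)/L_i$. Let $H_i/L_i$ be a complement to it in its normalizer. Then $(H_i,L_i,c_i)$ is a triple and $N_G(L_i)=NH_i$. So $H_i$ and $N_G(L_i)$ induce the same automorphisms of $L_i$.

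Choose compatible data $(T_i,\theta_i,\rho_i)$ for this triple. By 4.9, we may regard $\rho_i$ as defined on the stabilizer of $i$ in $G'$, through its action on $L_i$.

For each index $l$ in the orbit of $i$, choose $g_l\in G'$ sending $i$ to $l$. Define $(T_l,\theta_l)$ by transport along $g_l$. For $g\in G'$, the class $\rho_i(g_{gl}^{-1}\,g\,g_l)$ then defines a $g$-semilinear class of maps $T_l\to T_{gl}$. These classes compose according to the multiplication of $G'$.

The complex $T=\bigotimes_lT_l$, taken over all indices, is tilting over $B'$. Its endomorphism algebra is identified with $B$ by $\theta=\bigotimes_l\theta_l$ [20, Theorem 2.1]. Let $\rho(g)$ be the tensor product of the maps $T_l\to T_{gl}$, followed by the reordering of the factors with the Koszul signs.

The first two relations in 4.7.1 hold by construction. For the third, write $n=z\prod n_l$ with $z\in Z(N)$ and $n_l\in L'_l$. Then $n$ acts on $L_l$ as $n_l$, so the relation follows from those for the factors, the two scalars given by $z$ cancelling. We have obtained a graded equivalence.

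Let $g\in C_G(D)$ be inner. It normalizes each $L_l$, since it centralizes the noncentral subgroup $D_l$. The $g$-twist of the bimodule $B'$ is isomorphic to $B'$. Restricting to $B_l'$ and using the Krull–Schmidt theorem, we see that $g$ acts on $B'_l$ as conjugation by a unit $u_l$. In 4.7 we may thus take $u=\bigotimes u_l$, and then $a=\bigotimes a_l$. It follows that $\epsilon(g)$ is the product of the corresponding residues for the factors, all of which are $1$. Lemma 4.8 completes the proof. ∎

**4.11. Proof of Theorem 1.5.** We use induction on $|N:O_{p'}(Z(N))|$, and we may assume that $D\neq1$. All the triples produced in 4.2–4.6 inherit the hypothesis of the theorem. Indeed, they involve no new nonabelian simple group, and every section of $D$ is isomorphic to a subgroup of $D$.

By Proposition 4.2, we may assume that $m$ is $G$-stable for every $M$ as in 4.1. By Proposition 4.5, we may assume that $Z=Z(N)$ is a $p'$-group. By Proposition 4.3, applied to $MZ$, we may assume that
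$$m\text{ has defect zero only if } M\le Z. \tag{4.11.1}$$
By Proposition 4.4, we may assume that no $M$ with $Z\le M<N$ has index prime to $p$ in $N$.

If $M$ contains $C_N(D)$, then $(D,e)$ is a maximal Brauer pair of $m$. By the Frattini argument, $N/M$ is then a quotient of $E$. Therefore
$$C_N(D)\le M\quad\text{implies}\quad M=N. \tag{4.11.2}$$
Since $O_p(N)\le D$, this applies to $C_N(O_p(N))$, and so $O_p(N)=1$. By 4.11.1, the Fitting subgroup of $N$ is $Z$.

Suppose that $Z\le M<N$ and that $N/M$ is a $p$-group. If $D\cap M=1$, then $M=Z$ and $N=Z\times D$, contrary to $O_p(N)=1$. Hence $D\cap M$ is nontrivial, and its normalizer in $N$ is proper. Induction applies to both triples of Proposition 4.6, and gives (B). We may therefore assume that $N/Z$ is perfect.

The block of the product of the components $L_i$ of $N$ covered by $c$ is $G$-stable, and it covers a unique block $c_i$ of each $L_i$. The components for which $c_i$ has defect zero generate a normal subgroup of $G$. By 4.11.1 there are none.

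So every $D\cap L_i$ is noncentral, and $C_N(D)$ normalizes every $L_i$. By 4.11.2, so does $N$. The centralizer in $N$ of $F^*(N)=Z\prod L_i$ is $Z$, and hence $N/F^*(N)$ embeds in the solvable group $\prod\mathrm{Out}(L_i)$. As $N/Z$ is perfect, $N=F^*(N)$, and Proposition 4.10 applies. ∎

**4.12. Proof of Corollary 1.7.** By Theorem 1.5, it suffices to prove (B) when $D$ is cyclic. Graded equivalences in this case were studied by Marcus [12]; we give the argument in order to check compatibility.

We use induction on $|N:O_{p'}(Z(N))|$. By Theorem 1.5, we may assume that $N$ is quasi-simple with $p'$-centre and that $D\ne1$. Let $P\le D$ have order $p$. Indicate normalizers of $P$ by the index $1$, and let $c_1$ be the Brauer correspondent of $c$ in $N_1$. By induction, (B) holds for $(G_1,N_1,c_1)$.

Rouquier's theorem [22] gives the following description. The bimodule $c\,\mathcal ONc_1$ has a unique nonprojective indecomposable summand $V$. The projective cover of $V$ is a sum of indecomposable bimodules $\Pi_S$, one for each edge $S$ of the Brauer tree of $c$. As a left module, $\Pi_S$ is a multiple of the projective cover of $S$. Let $\Pi$ be the sum of those $\Pi_S$ for which the distance from $S$ to the exceptional vertex has a suitable parity. Then $\Pi\to V$ is a two-sided tilting complex.

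If the exceptional multiplicity is one, any vertex may be called exceptional, and we choose one fixed by $X$. This is possible because no element of $X$ reverses an edge: the tree then has $p$ vertices, and $|X|$ is odd when $p=2$.

Let $\Delta=\{(g,g_1)\in G\times G_1\mid gN=g_1N\}$. This group acts on $c\,\mathcal ONc_1$, and it contains $N\times N_1$ as a normal subgroup of $p'$-index. Restriction to that subgroup preserves projective covers and the absence of projective summands. So $V$ and its projective cover extend to $\Delta$. Our set of edges is $X$-stable, and hence the complex $T=(\Pi\to V)$ extends as well.

By 4.7, with $G_1$ in place of $G'$ and with $\rho(g)$ the action of $(g,g)$, we get a graded equivalence between $\mathcal OGc$ and $\mathcal OG_1c_1$.

Let $f_1$ be a block of $Y_1$ covering $c_1$, and set $f=\iota(f_1)$. The complex $f(T\otimes_{\mathcal ON_1}\mathcal OY_1)f_1$ is two-sided tilting between blocks of positive defect, so it does not consist of projective bimodules. Therefore the $p$-permutation bimodule $f\mathcal OYf_1$ is not projective.

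It follows that $\mathrm{Br}_v(f)\mathrm{Br}_v(f_1)\neq0$ for some $v\in Y_1$ of order $p$. This element is $Y_1$-conjugate to an element of $D$, so it generates $P$. Thus $\mathrm{Br}_P(f)f_1=f_1$, and the blocks $\mathrm{Br}_D(f)$ and $\mathrm{Br}_D(f_1)$ of $Y'$ are equal. Composing with a compatible equivalence for $(G_1,N_1,c_1)$ gives (B). ∎

## Abstract

We reduce Broué's abelian defect group conjecture, for arbitrary blocks and every prime $p$, to the quasi-simple groups with centre of order prime to $p$. For their blocks one needs derived equivalences which extend along $p'$-groups of outer automorphisms and respect the Brauer correspondence. The result holds over a complete discrete valuation ring and over its algebraically closed residue field. As a consequence, the conjecture holds for every finite group whose composition factors have cyclic Sylow $p$-subgroups.
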